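\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\OO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cX}{\mathcal X}\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fr}{\mathfrak r}
\newcommand{\Nm}{\mathrm N}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Pic}{Pic}
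\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{Central values, toral cycles, and real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a real quadratic field and $\pi$ a holomorphic newform of weight at least $2$. We study $L(s,\pi_E\otimes\chi)$ at the central point, as $\chi$ runs over the primitive ring class characters of $E$ of one conductor $c$. The order of conductor $c$ is assumed to have nearly the smallest possible regulator, and every $E$ has infinitely many such orders.

We prove an asymptotic formula for the first moment of the central values when the root number is $+1$, and of the central derivatives when it is $-1$. It follows that at least $c^{25/128-\eps}$ of these $L$-functions vanish to exactly the order forced by the root number. The results are unconditional.

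As an application, we show that the closed geodesics attached to $E$ span the rational homology of every Shimura curve over $\Q$, compact or not, whose quaternion algebra contains $E$.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we prove a nonvanishing theorem for the $L$-functions that control toral periods of modular forms. Let $E$ be a real quadratic field. A hyperbolic element of a congruence group with eigenvalues in $E$ gives a closed geodesic on a modular or Shimura curve, whose homology class is called an $E$-toral cycle. Assuming GRH, Ash and Yasaki \cite{AY} showed that these cycles span the homology of every modular curve. They also record a suggestion of Gross and Venkatesh \cite[\S12]{AY}: by Waldspurger's theorem, such a statement should follow from the nonvanishing of $L(1/2,\pi_E\otimes\chi)$ for suitable characters $\chi$ of finite order. They point out that no strong enough nonvanishing theorem was available. We obtain one by evaluating a first moment.

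Let $E$ have discriminant $D$, quadratic character $\chi_E$, ring of integers $\OO$ and fundamental unit $\epsilon>1$. A prime denotes Galois conjugation. The order $\OO_c=\Z+c\OO$ has fundamental unit $\eta_c>1$ and class number $h_c=|\Pic\OO_c|$.

Let $\pi$ be the unitary cuspidal representation of $\GL_2(\A_\Q)$ attached to a holomorphic newform of weight $k\ge2$, with any level and any character $\omega_\pi$. Let $\chi_0$ be a Hecke character of $E$ of finite order whose restriction to $\A_\Q^\times$ is $\omega_\pi^{-1}$. Put
\[\Pi=\pi_E\otimes\chi_0,\]
where $\pi_E$ is the base change, and let $\fn$ be the conductor of $\Pi$. The root number of $\Pi$ is $(-1)^\nu$ for some $\nu\in\{0,1\}$. Fix a positive integer $N$ divisible by $2D$, by the level of $\pi$, and by the norm of the conductor of $\chi_0$. Fix also a product $\fr$ of distinct ramified primes of $E$ that includes all those dividing $\fn$.

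\begin{definition}
An integer $c$ is \emph{admissible} if $(c,N)=1$ and $\eta_c\le c(\log c)^2$. For such $c$, let $\cX(c)$ be the set of primitive characters $\chi$ of $\Pic\OO_c$ such that $\chi(\fp)=1$ for all $\fp\mid\fr$.
\end{definition}

One always has $\eta_c\gg c$, so the admissible orders are those whose class number is nearly as large as possible. For every large $n$, the part prime to $N$ of the conductor of $\Z[\epsilon^n]$ is admissible. For $E=\Q(\sqrt5)$ these conductors are the Fibonacci numbers. In the basic case, $\omega_\pi=\chi_0=1$ and the level is prime to $D$. We may then take $\fr=\OO$, so that $\cX(c)$ consists of all the primitive characters.

The main results are as follows, with $c\to\infty$ through the admissible integers in the first two.
\begin{itemize}
\item The average of $L^{(\nu)}(1/2,\Pi\otimes\chi)$ over $\cX(c)$ is asymptotic to $2Z_c(1/2)$ if $\nu=0$, and to $4Z_c(1/2)\log c$ if $\nu=1$. Here $Z_c(1/2)$ is positive, and equals $L(1,\Ad\pi)L(1,\chi_E)/\zeta(2)$ up to Euler factors at $cN$ (Theorem~\ref{moment}).
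\item For at least $c^{25/128-\eps}$ characters $\chi\in\cX(c)$, the order of $L(s,\Pi\otimes\chi)$ at $s=1/2$ is exactly $\nu$ (Theorem~\ref{nonvan}). Corollary~\ref{curves} states this for elliptic curves.
\item The $E$-toral cycles span the rational homology of every Shimura curve over $\Q$ whose quaternion algebra contains $E$ (Theorem~\ref{toral}).
\end{itemize}

For imaginary quadratic fields, first moments over class groups were evaluated by Michel and Venkatesh \cite{MV} for central values and by Templier \cite{Te} for derivatives. For real fields the units get in the way: equidistribution of closed geodesics produces a nonvanishing twist by a character that may have infinite order. Michel asked whether a character of finite order can be found when the class number is large. Constantinescu and Nordentoft \cite{CN} explain this question and prove a version averaged over discriminants. They leave open whether the analytic methods for the first moment extend to real fields. Averages over real quadratic ring class groups also appear in a preprint of Van Order \cite{VO}, which we have not been able to check and do not use. For quadratic $\chi$ the problem becomes one of simultaneous nonvanishing of quadratic twists, for which see \cite{Di,Hu}. Only $O(c^\eps)$ members of $\cX(c)$ are quadratic.

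Sections~\ref{prelim} and \ref{adm} collect facts about the $L$-functions and the conductors. Section~\ref{formula} writes the moment as a main term plus sums of Hecke eigenvalues over the points of $\OO_c$ in boxes $|\alpha|\asymp A$, $|\alpha'|\asymp B$. The important boxes have $AB\asymp c^2$. Because of the units there are about $\log c$ of them, and each is as large as the main term for $\nu=0$ if estimated trivially.

In Section~\ref{sieve} a sieve saves a small power of $\log c$ in each box. This idea goes back to Holowinsky \cite{Ho}, and sieves are used in a similar way for the mixing conjecture in \cite{Kh,BBK,BM}. For $\nu=0$ the saving is far too small to sum over all the boxes.

The central step is Theorem~\ref{horo}, an equidistribution theorem for discrete horocycles at almost the smallest possible scale. In Section~\ref{hilbert} we apply it to a Hilbert modular form restricted to the diagonal. This disposes of all but $(\log\log c)^{O(1)}$ of the boxes, and the sieve handles the rest. The proof of Theorem~\ref{horo} averages over products of small primes and then counts close pairs of points, as in Linnik's basic lemma \cite{ELMV}. Kim's recent proof of the mixing conjecture for CM points \cite{Ki} also combines such an average with a count of pairs. We need a rate of convergence, and we need to come within a factor $\exp((\log\log c)^{O(1)})$ of the critical scale.

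The moment is evaluated in Section~\ref{main}, and Section~\ref{shimura} treats Shimura curves. Section~\ref{limits} says what the method does not give.

\section{Preliminaries on ring class characters and their $L$-functions}\label{prelim}

Throughout, $c$ is large and $\cL=\log\log c$. Implied constants may depend on $E,\pi,\chi_0,N$ and $\eps$. The letter $C$ denotes an absolute constant that may change from line to line. We write $\tau$ for the number of divisors of an integer or an ideal, and $\omega(n)$ for the number of primes dividing $n$.

For $\alpha\in E$ put $t(\alpha)=(\alpha-\alpha')/\sqrt D$. Then $t$ maps $\OO$ onto $\Z$ with kernel $\Z$, and $\OO_e=\{\alpha\in\OO: e\mid t(\alpha)\}$. The class number formula is
\begin{equation}\label{cnf}
h_e\,[\OO^\times:\OO_e^\times]=h_1\Psi(e),\qquad \Psi(e)=e\prod_{p\mid e}\Bigl(1-\frac{\chi_E(p)}p\Bigr).
\end{equation}
Let $\psi$ be the standard character of $\A_\Q/\Q$. We use the additive character $\psi_E=\psi\circ t$ of $\A_E/E$, which is unramified at every finite place.

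Since $\pi_\infty$ is a discrete series, $\pi$ is not induced from $E$, so $\Pi$ is cuspidal. Write $L(s,\Pi)=\sum\lambda(\fa)\Nm\fa^{-s}$ and $\lambda^*(\fa)=\lambda(\fa)\Nm\fa^{-1/2}$. Both functions are taken to be zero on nonintegral ideals. By Deligne's theorem the inverse roots of the Euler factors have absolute value at most $1$, so $|\lambda(\fa)|\le\tau(\fa)$. The condition on $\chi_0$ says that the Galois conjugate of $\Pi$ is its contragredient. Hence
\[\lambda(\fa')=\overline{\lambda(\fa)},\qquad \fn'=\fn.\]
The central character $\omega_\Pi=\chi_0/\chi_0'$ is trivial on $\A_\Q^\times$. Put $L_\infty(s)=\Gamma_\C(s+\frac{k-1}2)^2$ and $Q=D\sqrt{\Nm\fn}\,c^2$.

\begin{lemma}\label{afe}
For $\chi\in\cX(c)$, the function $\Lambda(s)=Q^sL_\infty(s)L(s,\Pi\otimes\chi)$ satisfies $\Lambda(s)=(-1)^\nu\Lambda(1-s)$. Moreover
\[L^{(\nu)}(\tfrac12,\Pi\otimes\chi)=2\sum_{(\fa,c)=1}\lambda^*(\fa)\chi(\fa)V\Bigl(\frac{\Nm\fa}Q\Bigr),\qquad
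V(y)=\frac1{2\pi i}\int_{(2)}\frac{L_\infty(\frac12+z)}{L_\infty(\frac12)}\,\frac{y^{-z}\,dz}{z^{\nu+1}}.\]
For each $j\ge0$ we have $y^jV^{(j)}(y)\ll_j(1+|\log y|)(1+y)^{-5}$.
\end{lemma}

\begin{proof}
As a Hecke character, $\chi$ has conductor $c\OO$ and is trivial at infinity. So $\Pi\otimes\chi$ has conductor $\fn c^2$. Its $L$-function equals that of its Galois conjugate, which is its contragredient.

We compare local root numbers, taken with respect to $\psi_E$. The places not dividing $c$ contribute the root number of $\Pi$ times $\chi(\fn)$. Since $\fn'=\fn$, the ideal $\fn$ is a rational integer times a divisor of $\fr$, and $\chi(\fn)=1$. If $p^r\|c$, the places above $p$ contribute $\omega_{\Pi,p}(p^r)w_p^2=w_p^2$, where $w_p$ is the product of the root numbers of $\chi$ at those places. Galois conjugation inverts both $\chi$ and $\psi_E$, so $w_p=\overline{w_p}$ and $w_p^2=1$.

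The formula follows by moving the line of integration in $\int_{(2)}\Lambda(\frac12+z)z^{-\nu-1}dz$ to $\Re z=-2$. The bounds on $V$ follow by moving its line to $\Re z=5$ or $\Re z=-1/4$.
\end{proof}

\begin{definition}
For $\Re s>1/2$, put
$Z_c(s)=\sum_{\fl\mid\fr}\sum_{j\ge1,\ (j,c)=1}\lambda(j\fl)\Nm(j\fl)^{-s}$.
\end{definition}

\begin{lemma}\label{Z}
Up to Euler factors at the primes dividing $cN$, the series $Z_c(s)$ equals $L(2s,\Ad\pi)L(2s,\chi_E)/\zeta(4s)$. It is holomorphic and $\ll c^\eps|s|^{O(1)}$ for $\Re s\ge3/8$. Also $Z_c(1/2)>0$, and
\[Z_c(1/2)\gg\cL^{-C},\qquad Z_c'(1/2)\ll\cL\,Z_c(1/2).\]
\end{lemma}

\begin{proof}
The series is an Euler product over the rational primes. Let $p\nmid cN$, let $a,b$ be the Satake parameters of $\pi_p$, and put $X=p^{-2s}$. The factor at $p$ is $(1-aX/b)^{-1}(1-bX/a)^{-1}$ if $p$ is inert. If $p$ splits, it is this multiplied by $(1+X)/(1-X)$. This gives the first assertion. The function $L(s,\Ad\pi)$ is entire and positive at $s=1$ \cite{GJ}. The factors at $p\mid N$ converge absolutely for $\Re s>0$, and the bound in $\Re s\ge3/8$ follows.

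The factors at $p\mid N$ are positive at $s=1/2$. For split $p$ the factor is $\sum_j|\lambda(\fp^j)|^2p^{-j}$. For other $p$, the series $P(x)=\sum_j\lambda(\fp^j)x^j$ is real and has no zero or pole in $|x|<1$, so it is positive on $(-1,1)$. The factor is then $P(x)$ or $(P(x)+P(-x))/2$, with $x=\Nm\fp^{-1/2}$.

For $p\mid c$, the omitted factor is $1+O(1/p)$ at $s=1/2$, with logarithmic derivative $O(p^{-1}\log p)$. Finally, $\sum_{p\mid c}1/p\ll\log\cL$ and $\sum_{p\mid c}p^{-1}\log p\ll\cL$.
\end{proof}

\section{The admissible conductors}\label{adm}

\begin{lemma}\label{exist}
For all large $n$, the largest divisor $c_n$ of $t(\epsilon^n)$ prime to $N$ is admissible, and $\epsilon^n/n\ll c_n\ll\epsilon^n$.
\end{lemma}

\begin{proof}
We have $t(\epsilon^n)\sqrt D=\epsilon'^n((\epsilon/\epsilon')^n-1)$, and $\epsilon/\epsilon'$ is not a root of unity. The $p$-adic logarithm therefore gives $v_p(t(\epsilon^n))\le v_p(n)+O(1)$ for each $p\mid N$. So $c_n\gg\epsilon^n/n$. Since $\epsilon^n\in\OO_{c_n}$, we get $\eta_{c_n}\le\epsilon^n\ll c_n\log c_n$.
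\end{proof}

From now on $c$ is admissible. Then $\eta_c=\epsilon^n$ with $n\ll\log c$, and \eqref{cnf} gives $h_c\gg c^{1-\eps}$. We shall need to know that $c$ does not have too many small prime factors.

\begin{lemma}\label{Xi}
Put $\delta=1/\log\cL$ and $\Xi=\prod_{p\mid c}(1+64p^{\delta-1})$. Then $\Xi\le\exp((\log\cL)^C)$.
\end{lemma}

\begin{proof}
For $p\mid c$, let $r(p)$ be the least $r\ge1$ with $p\mid t(\epsilon^r)$. It divides both $n$ and $p-\chi_E(p)$. The primes with $r(p)=r$ divide $t(\epsilon^r)$, so there are $O(r)$ of them, and they are congruent to $\pm1$ modulo $r$. Hence
\[\sum_{p\mid c}p^{\delta-1}\ll\sum_{r\mid n}\sum_{j\ll r}(jr)^{\delta-1}\ll\delta^{-1}\sum_{r\mid n}r^{2\delta-1}\le\delta^{-1}\prod_{\ell\mid n}(1-\ell^{2\delta-1})^{-1}.\]
The integer $n$ has $O(\cL)$ prime factors $\ell$. So the last product is at most the same product taken over all primes $\ell\le\cL^2$. For these primes $\ell^{2\delta}\le\exp(4)$, and Mertens' theorem bounds the product by $(\log\cL)^C$.
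\end{proof}

\section{A formula for the first moment}\label{formula}

Fix a smooth function $U_0$ on $(0,\infty)$ with values in $[0,1]$, equal to $1$ on $(0,1/2]$ and to $0$ on $[2,\infty)$. Put $U(x)=U_0(x/\eta_c)-U_0(\eta_cx)$. Then $U$ is supported in $[1/(2\eta_c),2\eta_c]$, and
\[U(1)=1,\qquad \sum_{j\in\Z}U(\eta_c^{2j}x)=1,\qquad x^jU^{(j)}(x)\ll_j1.\]
For squarefree $m\mid c$ put $\beta(m)=\Psi(c/m)/\Psi(c)$. Since $c$ is odd,
\[\beta(m)\le\frac{2^{\omega(m)}}m,\qquad \theta:=\sum_{m\mid c}\mu(m)\beta(m)=\prod_{p\mid c}(1-\beta(p))\gg\cL^{-C}.\]

\begin{lemma}\label{orth}
For an integral ideal $\fa$ prime to $c$,
\[\sum_{\chi\in\cX(c)}\chi(\fa)=\frac{h_c}{2\tau(\fr)}\sum_{\fl\mid\fr}\sum_{m\mid c}\mu(m)\beta(m)\sum_{\substack{\alpha\in\OO_{c/m}\\ \alpha\OO=\fa\fl}}U(|\alpha/\alpha'|).\]
In particular, $|\cX(c)|=h_c\theta\,\tau(\fr)^{-1}(1+O(c^{-1/3}))\gg c^{1-\eps}$.
\end{lemma}

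\begin{proof}
The condition at $\fr$ is detected by $\tau(\fr)^{-1}\sum_{\fl\mid\fr}\chi(\fl)$. By M\"obius inversion, the sum of $\chi(\fa\fl)$ over the primitive $\chi$ equals the sum of $\mu(m)h_{c/m}$ over those $m\mid c$ for which $\fa\fl$ has a generator in $\OO_{c/m}$. When such generators exist, they form $[\OO_{c/m}^\times:\OO_c^\times]$ orbits under $\OO_c^\times$. The values of $U$ on each orbit add up to $2$. Now use \eqref{cnf}.

Take $\fa=\OO$. The rational $\alpha$ are $\pm1$, with $\fl=\OO$, and they give the main term. There are $O(\log c)$ other $\alpha$ in the sum. They satisfy $c/m\le|t(\alpha)|\ll\eta_c^{1/2}$, so they occur only for $m\gg c^{0.49}$.
\end{proof}

\begin{definition}
A \emph{box} is a tuple $(m,d,A,B)$, where $md$ is a squarefree divisor of $c$ and $A,B$ are integral powers of $2$ with $AB\ge1/4$ and $1\le A/B\le8\eta_c$. We attach to it the numbers
\[e=c/m,\qquad \rho=\sqrt{AB}/c,\qquad \kappa=(1+|\log\rho|)(1+\rho)^{-10},\]
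and
\[\Sigma=\max_{\fl\mid\fr}\ \sup_{W\in\cW}\ \Biggl|\sum_{\substack{\alpha\in\OO_e\setminus\Z\\ d\mid\alpha,\ (\alpha,m)=1}}\lambda^*(\alpha\fl^{-1})\,W\Bigl(\frac\alpha A,\frac{\alpha'}B\Bigr)\Biggr|.\]
Here $\cW$ is a fixed, sufficiently large, bounded set of smooth functions supported in $1/2\le|y_1|,|y_2|\le2$.
\end{definition}

For fixed $m$ and $d$ we have $\sum_{A,B}\kappa\ll(\log c)^3$.

\begin{theorem}\label{reduce}
Let $\mathcal M(c)$ be the average of $L^{(\nu)}(1/2,\Pi\otimes\chi)$ over $\cX(c)$. Then
\[\mathcal M(c)=2\Res_{z=0}\frac{L_\infty(\frac12+z)}{L_\infty(\frac12)}\frac{Z_c(\frac12+z)Q^z}{z^{\nu+1}}+O\bigl(c^{-1/5}+\cL^C\mathcal R\bigr),\qquad
\mathcal R=\sum_{\rm boxes}\frac{2^{\omega(m)}}m\,\kappa\,\Sigma.\]
\end{theorem}

\begin{proof}
By Lemmas~\ref{afe} and \ref{orth}, $\mathcal M(c)$ equals $1+O(c^{-1/3})$ times
\[\frac1\theta\sum_{\fl\mid\fr}\sum_{m\mid c}\mu(m)\beta(m)\sum_{\substack{\alpha\in\OO_{c/m}\\(\alpha,c)=1}}\lambda^*(\alpha\fl^{-1})\,U(|\alpha/\alpha'|)\,V\Bigl(\frac{|\Nm\alpha|}{Q\,\Nm\fl}\Bigr).\]
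The rational integers in $\fl$ are the multiples of $\Nm\fl$. So the rational $\alpha$ contribute
\[2\sum_{\fl\mid\fr}\sum_{(j,c)=1}\lambda^*(j\fl)V(\Nm(j\fl)/Q).\]
Insert the integral for $V$ and move to $\Re z=-1/8$. By Lemma~\ref{Z} this gives the stated residue, which is $O(c^\eps)$, with an error $O(c^{-1/4+\eps})$.

Now let $\alpha\in\OO_e\setminus\Z$. If $p\mid e$, then $\alpha$ is congruent to a rational integer modulo $p$, so $\alpha$ is prime to $p$ unless $p\mid\alpha$. Therefore the indicator function of $(\alpha,c)=1$ is that of $(\alpha,m)=1$ multiplied by $\sum\mu(d)$, summed over the $d\mid c$ with $(d,m)=1$ and $d\mid\alpha$. Insert smooth dyadic partitions of unity in $|\alpha|$ and $|\alpha'|$. On the piece $|\alpha|\asymp A$, $|\alpha'|\asymp B$, the weight is $\kappa W(\alpha/A,\alpha'/B)$ with $W\in\cW$. It vanishes unless $AB\ge1/4$ and $(8\eta_c)^{-1}\le A/B\le8\eta_c$. Replacing $\alpha$ by $\alpha'$ conjugates $\lambda^*(\alpha\fl^{-1})$, so we may assume $A\ge B$.
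\end{proof}

\section{Application of Henriot's theorem}\label{sieve}

We first recall the special case that we need of Henriot's uniform version of the Nair--Tenenbaum bound \cite[Corollary~2 and the remark after Corollary~1]{He}.

\begin{theorem}\label{henriot}
Let $F\ge0$ be multiplicative, with $F(p^j)\le(j+1)^2$. Let $P\in\Z[x]$ be a monic irreducible quadratic of discriminant $\Delta$, with $\varrho(p)$ roots modulo $p$. Let $\|P\|$ be the sum of the absolute values of its coefficients. If $X\ge C\|P\|^{1/30}$, then
\[\sum_{X<x\le2X}F(|P(x)|)\ll X\prod_{p\mid\Delta}\Bigl(1+\frac1p\Bigr)^C\prod_{2<p\le X}\Bigl(1-\frac{\varrho(p)}p\Bigr)\prod_{p\le X,\ p\nmid\Delta}\Bigl(1+\frac{F(p)\varrho(p)}p\Bigr).\]
\end{theorem}

Let $\lambda_\pi(p)$ be the normalized Hecke eigenvalue of $\pi$. The next lemma follows Elliott, Moreno and Shahidi \cite{EMS}.

\begin{lemma}\label{ems}
Summing over the primes $p\le X$ that split in $E$ and do not divide $N$, we have
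\[\sum_p\frac{2(|\lambda_\pi(p)|-1)}p\le-\frac1{18}\log\log X+O(1).\]
\end{lemma}

\begin{proof}
Put $b(p)=|\lambda_\pi(p)|^2-1$. For $0\le x\le2$ we have $(x+1)^2\le9$, and hence $x-1\le(x^2-1)/2-(x^2-1)^2/18$. So $|\lambda_\pi(p)|-1\le b(p)/2-b(p)^2/18$.

The number $b(p)$ is the coefficient of $\Ad\pi_E$ at each of the two primes above $p$. By \cite{GJ} and Rankin--Selberg theory, $L(s,\Ad\pi_E)$ is holomorphic and nonzero at $s=1$, while $L(s,\Ad\pi_E\times\Ad\pi_E)$ has a pole there. Take logarithms at $s=1+1/\log X$. Since the $b(p)$ are bounded, this gives $\sum 2b(p)/p=O(1)$ and $\sum2b(p)^2/p\ge\log\log X-O(1)$.
\end{proof}

\begin{lemma}\label{sievebound}
For every box the following bounds hold.
\begin{enumerate}
\item[(i)] If $\rho<c^{-1/10}$, then $\Sigma\ll mc^{-1/20}$.
\item[(ii)] If $c^{-1/10}\le\rho\le c^{1/10}$, then $\Sigma\ll m\rho(\log c)^{-1/20}$.
\end{enumerate}
\end{lemma}

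\begin{proof}
Choose $\vartheta\in\OO$ with $t(\vartheta)=1$, and write $\alpha=x+y\vartheta$. Then $y$ is a nonzero multiple of $e$ with $|y|\ll A$, so there are $O(A/e)$ values of $y$. For each of them, $x$ lies in an interval of length $4B$. In case (i) the divisor bound gives
\[\Sigma\ll\frac{c^\eps A(B+1)}{e\sqrt{AB}}=c^\eps m\Bigl(\rho+\frac{\sqrt{A/B}}c\Bigr),\]
which suffices because $A/B\le8\eta_c$.

In case (ii) we have $c^{1/3}\le B\le A\le c^2$. Define a multiplicative function by $F(p)=|\lambda_\pi(p)|$ for split $p\nmid N$, and by $F(p^j)=(j+1)^2$ for all other prime powers. Then $|\lambda(\alpha\fl^{-1})|\le F(|\Nm\alpha|)$. Fix $y$, and translate $x$ by an integer so that its interval lies in $(5B,10B]$. Now $\Nm\alpha$ is a monic irreducible quadratic $P(x)$ with discriminant $Dy^2$ and $\|P\|\ll c^4$. For $p\nmid Dy$ it has $1+\chi_E(p)$ roots modulo $p$. The primes dividing $Dy$ affect the bound of Theorem~\ref{henriot} by a factor $O(\cL^C)$. By Lemma~\ref{ems}, the sum of $F(|P(x)|)$ is therefore $\ll B\cL^C(\log c)^{-1/18}$. Sum over $y$ and divide by $\sqrt{AB}$.
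\end{proof}

\section{Discrete horocycles}\label{horosec}

In $\SL_2(\R)$ put
\[n(x)=\begin{bmatrix}1&x\\0&1\end{bmatrix},\qquad \bar n(x)=\begin{bmatrix}1&0\\x&1\end{bmatrix},\qquad a(y)=\begin{bmatrix}y^{1/2}&0\\0&y^{-1/2}\end{bmatrix}.\]
Let $X_+$, $X_-$ and $H$ be the derivatives along right translation by $n(x)$, $\bar n(x)$ and $a(\exp x)$. Set $R=\exp(\cL^3)$. In this section $e$ is any integer and $y$ any real number such that
\[c/R\le e\le c,\qquad R^{-1}\le ey\le R.\]
We study the points $x_j=n(j/e)a(y)$ for $0\le j<e$, beginning with a count of close pairs.

\begin{lemma}\label{pairs}
Let $M\le\exp(2\cL^5)$ be a positive integer prime to $e$, and put $\sigma=\sqrt{M/e}$. Let $\mathcal N$ be the number of triples $(j_1,j_2,\gamma)$ with $\gamma\in\Gamma_0(M)$ such that $x_{j_1}^{-1}\gamma x_{j_2}$ has diagonal entries in $[1/2,2]$ and off-diagonal entries in $[-10\sigma,10\sigma]$. Then $\mathcal N\ll R^3e$.
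\end{lemma}

\begin{proof}
Write $\gamma=\left[\begin{smallmatrix}a&b\\r&d\end{smallmatrix}\right]$. Then
\[n(-j_1/e)\,\gamma\,n(j_2/e)=\begin{bmatrix}u/e&w/e^2\\r&v/e\end{bmatrix},\]
where $u=ea-rj_1$, $v=ed+rj_2$ and $w=e^2b+eaj_2-edj_1-rj_1j_2$. The hypotheses give
\[uv-rw=e^2,\qquad u,v>0,\qquad M\mid r,\qquad |r|,|w|\le10R\sqrt{Me}=e^{1/2+o(1)}.\]
Put $g=(r,e)$. It divides $u$, $v$ and $w$. Given $(u,v,r,w)$, the congruence $rj_1\equiv-u\pmod e$ leaves at most $g$ choices of $j_1$. Each choice determines $\gamma n(j_2/e)$, and hence $j_2$ and $\gamma$.

If $r=0$, then $a=d=1$ and $w=e(eb+j_2-j_1)$. This forces $w=0$, $j_1=j_2$ and $\gamma=1$, so there are $e$ triples. If $r\ne0$ and $w=0$, then $uv=e^2$. The number of such triples is at most $\tau(e^2)\sum_r(r,e)\le e^{1/2+o(1)}$.

Suppose $rw\ne0$. Since $(M,e)=1$, the number $i=(r/gM)(w/g)$ is a product of two integers. It satisfies
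\[0<|i|\le I_g:=100R^2e/g^2,\qquad (u/g)(v/g)=(e/g)^2+Mi.\]
So the number of triples is
\[\ll\sum_{g\mid e}g\sum_{0<|i|\le I_g}\tau(|i|)\,\tau\bigl((e/g)^2+Mi\bigr),\]
where the second divisor function is taken to be $0$ at nonpositive arguments. The terms with $g>e^{1/10}$ contribute $O(e^{0.95})$, by the divisor bound. If $g\le e^{1/10}$, then $I_g\ge e^{4/5}$, and $(e/g)^2$ is prime to $M$ and much larger than $MI_g$. Shiu's theorem on multiplicative functions in short progressions \cite{Sh} then gives
\[\sum_{|i|\le I_g}\tau\bigl((e/g)^2+Mi\bigr)^2\ll I_g\frac M{\varphi(M)}(\log c)^3.\]
By Cauchy--Schwarz, the inner sum above is $O(I_g(\log c)^4)$. These terms contribute $O(R^2e(\log c)^4\sum_{g\mid e}1/g)$, which is $O(R^3e)$.
\end{proof}

\begin{theorem}\label{horo}
Let $q\le R$. Let $G$ be a smooth function on $\Gamma_1(q)\backslash\SL_2(\R)$ such that
\[\|G\|_\infty\le R,\qquad \|HG\|_\infty\le R,\qquad \|X_\pm G\|_\infty\le c^{1/2}\exp(-\cL^6).\]
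Write $\int G$ for its integral against the invariant probability measure. Then
\[\frac1e\sum_{j\bmod e}G(x_j)=\int G+O(R^{-1}).\]
\end{theorem}

\begin{proof}
Subtract the mean, so that $\int G=0$ and $\|G\|_2\le R$. Let $J=\lfloor\cL^4\rfloor$, and let $M$ be the product of the first $J$ primes that exceed $256$ and do not divide $eq$. These primes are less than $(\log c)^2$, so $M\le\exp(2\cL^5)$. For $d\mid M$ put
\[G_d(g)=G(a(d)\,g\,a(d)^{-1}),\qquad\text{and let}\qquad \widetilde G=2^{-J}\sum_{d\mid M}G_d.\]
All these functions are left invariant under $\Gamma=\Gamma_1(q)\cap\Gamma_0(M)$. Conjugation by $a(d)$ takes $n(j/e)a(y)$ to $n(dj/e)a(y)$, and $d$ is prime to $e$. Hence
\begin{equation}\label{inv}
\sum_jG(x_j)=\sum_j\widetilde G(x_j).
\end{equation}

First we show that $\widetilde G$ is small in $L^2$ of the probability measure. Let $d_1,d_2\mid M$ and put $d_3=d_1d_2/(d_1,d_2)^2$. The inner product of $G_{d_1}$ and $G_{d_2}$ is a matrix coefficient, between two right translates of $G$, of the averaging operator for the double coset $\Gamma_1(q)\diag(d_1,d_2)\Gamma_1(q)$. Up to a diamond operator, this is the normalized Hecke operator of degree $d_3$. On functions of mean zero its norm is at most $\prod_{\ell\mid d_3}2\ell^{-1/4}\le2^{-\omega(d_3)}$, by the exponent $1/4$ towards the Ramanujan conjecture \cite{GJ}; see \cite{COU}. Therefore
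\begin{equation}\label{small}
\|\widetilde G\|_2^2\le4^{-J}R^2\prod_{\ell\mid M}\bigl(2+2\cdot\tfrac12\bigr)=(3/4)^JR^2.
\end{equation}

Next we thicken the points. With $\sigma=\sqrt{M/e}$, let
\[\Omega=\{n(x)a(s)\bar n(x'):\ |x|,|x'|\le\sigma,\ |\log s|\le R^{-2}\}.\]
For a fixed Haar measure, $\Omega$ has volume $|\Omega|\asymp M/(eR^2)$, and $\Gamma\backslash\SL_2(\R)$ has volume $O(R^3M)$. Conjugation by $a(d)$ fixes $a(s)$ and multiplies $x$ and $x'$ by at most $M$. So for $h\in\Omega$,
\[|\widetilde G(gh)-\widetilde G(g)|\ll M\sigma c^{1/2}\exp(-\cL^6)+R^{-1}\ll R^{-1}.\]
Define
\[P(g)=\frac1{e|\Omega|}\sum_j\sum_{\gamma\in\Gamma}1_\Omega(x_j^{-1}\gamma g).\]
By \eqref{inv} and unfolding, $e^{-1}\sum_jG(x_j)$ equals the Haar integral of $\widetilde GP$ over $\Gamma\backslash\SL_2(\R)$, up to $O(R^{-1})$.

Unfold the Haar integral of $P^2$. A triple $(j_1,j_2,\gamma)$ contributes at most $1/(e^2|\Omega|)$, and it contributes only if $x_{j_1}^{-1}\gamma x_{j_2}\in\Omega\Omega^{-1}$. Such triples are counted by Lemma~\ref{pairs}. Cauchy--Schwarz and \eqref{small} now give
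\[\Bigl|\int_{\Gamma\backslash\SL_2(\R)}\widetilde GP\Bigr|^2\ll R^3M\cdot(3/4)^JR^2\cdot\frac{\mathcal N}{e^2|\Omega|}\ll(3/4)^JR^{10}.\]
Since $J=\lfloor\cL^4\rfloor$ and $\log R=\cL^3$, this is $O(R^{-2})$.
\end{proof}

\section{The sums $\Sigma$ and Hilbert modular forms}\label{hilbert}

Set $T=\exp(\cL^2)$.

\begin{definition}
A box is \emph{central} if $md\le T$ and $T^{-2}\le\rho\le T^2$. A central box is \emph{critical} if $A/B>c\exp(-3\cL^6)$.
\end{definition}

Since $c$ is admissible, only $O(\cL^8)$ pairs $(A,B)$ occur in critical boxes.

\begin{theorem}\label{autbound}
For every box, $\Sigma\ll16^{\omega(md)}/d$. For a central box that is not critical, $\Sigma\ll16^{\omega(md)}/(dR)$.
\end{theorem}

\begin{proof}
We first remove the conditions at $md$. For $\fp\mid c$, the Hecke relation reads
\[\lambda^*(\fa)1_{\fp\mid\fa}=\lambda^*(\fp)\lambda^*(\fa\fp^{-1})-\omega_\Pi(\fp)\Nm\fp^{-1}\lambda^*(\fa\fp^{-2}).\]
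The absolute values of the two coefficients on the right add up to at most $3\Nm\fp^{-1/2}$. Apply this identity at each $\fp\mid d$, and apply it to $1-1_{\fp\mid\fa}$ at each $\fp\mid m$. We find that $\Sigma$ is at most $16^{\omega(md)}/d$ times the supremum of the absolute values of the sums
\[S=\sum_{\alpha\in\OO_e\setminus\Z}\lambda^*(\alpha\fb^{-1})\,W\Bigl(\frac\alpha A,\frac{\alpha'}B\Bigr),\qquad \fb\mid\fr(md)^2,\quad W\in\cW.\]
It remains to show that $S\ll1$ always, and that $S\ll R^{-1}$ for a central box that is not critical.

Let $\phi_W\in\Pi$ be the cusp form that is the normalized newvector at all finite places and equals $W$ in the archimedean Kirillov model. It is a smooth vector. The Lie algebra acts on the Kirillov model by differential operators, so each Sobolev norm of $\phi_W$ is bounded for $W\in\cW$. The supremum of a cusp form of fixed level is bounded by a Sobolev norm. Hence $\phi_W$ and its first derivatives are uniformly bounded. For these standard facts see \cite[\S2]{BH}.

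Let $b$ be a finite idele generating $\fb$. For $g\in\SL_2(\R)^2$ put $F(g)=\phi_W(g\diag(b^{-1},1))$. This function obeys the same bounds as $\phi_W$. It is left invariant under the diagonal copy of $\Gamma_1(q)$, where $q=\Nm(\fb\fn)$. With $Y=\sqrt{A/B}\ge1$, define
\[G(g)=F\bigl(g\,a(1/Y),\ g\,a(Y)\bigr),\qquad g\in\SL_2(\R).\]
Then
\begin{equation}\label{deriv}
G\ll1,\qquad HG\ll1,\qquad X_\pm G\ll Y.
\end{equation}
Also $G(-g)=G(g)$, because $\omega_\Pi$ is trivial on $\A_\Q^\times$. The Fourier expansion of $\phi_W$ with respect to $\psi_E$ gives
\begin{equation}\label{fourier}
G(n(x)a(y))=\sum_{0\ne\alpha\in\fb}\lambda^*(\alpha\fb^{-1})\,W(\alpha y/Y,\ \alpha'yY)\exp(2\pi i\,t(\alpha)x).
\end{equation}
Take $y=1/\sqrt{AB}$. Averaging over $x=j/e$ selects the $\alpha$ with $e\mid t(\alpha)$, and integrating over $x$ selects those with $t(\alpha)=0$. Thus
\begin{equation}\label{Sdiff}
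S=\frac1e\sum_{j\bmod e}G(n(j/e)a(y))-\int_0^1G(n(x)a(y))\,dx.
\end{equation}
In particular $S\ll1$.

Suppose now that the box is central and not critical. Then
\[q\ll T^4,\qquad e\ge c/T,\qquad T^{-3}\le ey=\frac1{m\rho}\le T^2,\qquad Y\le c^{1/2}\exp(-\tfrac32\cL^6).\]
By \eqref{deriv}, Theorem~\ref{horo} applies. So the first term of \eqref{Sdiff} is $\int G+O(R^{-1})$. We show the same for the second term.

If $A>4B$, no rational $\alpha$ contributes to \eqref{fourier} for any $y$, because of the support of $W$. So the integral of $G$ over every closed horocycle at $\infty$ is zero. These horocycles equidistribute as $y\to0$ \cite{Sa}, and therefore $\int G=0$ as well.

If $A\le4B$, then $Y\le2$, and we write the second term as
\[\int_0^1\frac1e\sum_{j\bmod e}G\bigl(n(j/e)a(y)\,n(s/(ey))\bigr)\,ds.\]
Here $s/(ey)\le T^3$. The right translate of $G$ by $n(s/(ey))$ has the same mean as $G$, and its first derivatives are $O(T^6)$. Theorem~\ref{horo} applies to each translate and gives $\int G+O(R^{-1})$.
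\end{proof}

\section{The first moment and nonvanishing}\label{main}

\begin{theorem}\label{moment}
Let $c$ be admissible, and put $\mathcal E=\exp(-\cL/(25\log\cL))$. If $\nu=0$, then
\[\frac1{|\cX(c)|}\sum_{\chi\in\cX(c)}L(\tfrac12,\Pi\otimes\chi)=2Z_c(\tfrac12)+O(\mathcal E).\]
If $\nu=1$, then
\[\frac1{|\cX(c)|}\sum_{\chi\in\cX(c)}L'(\tfrac12,\Pi\otimes\chi)=2Z_c(\tfrac12)\Bigl(\log Q+\frac{L_\infty'}{L_\infty}(\tfrac12)\Bigr)+2Z_c'(\tfrac12)+O(\mathcal E).\]
As $c\to\infty$, these averages are asymptotic to $2Z_c(1/2)$ and $4Z_c(1/2)\log c$ respectively.
\end{theorem}

\begin{proof}
The main terms are the residues in Theorem~\ref{reduce}. The last assertion follows from Lemma~\ref{Z}, since $\mathcal E$ is smaller than every negative power of $\cL$. So it is enough to show that
\begin{equation}\label{goal}
\mathcal R\ll\exp\bigl(-\cL/(21\log\cL)\bigr).
\end{equation}
With $\delta$ and $\Xi$ as in Lemma~\ref{Xi}, we have $\sum_{m,d}32^{\omega(md)}(md)^{\delta-1}=\Xi$. We divide the boxes into four classes.

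First take the boxes with $md>T$ or $\rho>T^2$. By Theorem~\ref{autbound}, each contributes $O(\kappa\,32^{\omega(md)}/(md))$. If $md>T$, we use $1/(md)\le T^{-\delta}(md)^{\delta-1}$. If $\rho>T^2$, we use the decay of $\kappa$. The total is $O(\Xi\,T^{-\delta}(\log c)^3)$.

Next take the boxes with $md\le T$ and $\rho<T^{-2}$. Lemma~\ref{sievebound} gives $\Sigma\ll mT^{-2}$. Since $\sum_{md\le T}2^{\omega(m)}\ll T^{3/2}$, the total is $O(T^{-1/2}(\log c)^3)$.

The central boxes that are not critical contribute $O(\Xi R^{-1}(\log c)^3)$, by Theorem~\ref{autbound}. By Lemma~\ref{Xi}, each of the three totals so far is $O(1/\log c)$.

For a critical box we combine Theorem~\ref{autbound} with Lemma~\ref{sievebound}(ii):
\[\frac{2^{\omega(m)}}m\Sigma\ll32^{\omega(md)}\min\Bigl(\frac1{md},\ \frac\rho{(\log c)^{1/20}}\Bigr)\le32^{\omega(md)}(md)^{\delta-1}\rho^\delta(\log c)^{-\delta/20}.\]
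Here $\kappa\rho^\delta\ll\cL^2$, and there are $O(\cL^8)$ pairs $(A,B)$. So the critical boxes contribute $O(\cL^{10}\,\Xi\exp(-\cL/(20\log\cL)))$. Lemma~\ref{Xi} now gives \eqref{goal}.
\end{proof}

\begin{theorem}\label{nonvan}
Let $\eps>0$. For every sufficiently large admissible $c$, there are at least $c^{25/128-\eps}$ characters $\chi\in\cX(c)$ such that
\[\operatorname{ord}_{s=1/2}L(s,\Pi\otimes\chi)=\nu.\]
\end{theorem}

\begin{proof}
We use the subconvex bound of Wu \cite[Theorem~1.1]{Wu}, with the exponent $7/64$ of \cite{BB}. For a unitary Hecke character $\xi$ of $E$ of analytic conductor $C(\xi)$, it states that $L(1/2,\Pi\otimes\xi)\ll C(\xi)^{103/256+\eps}$. Taking $\xi=\chi|\cdot|^{iy}$ gives
\[L(\tfrac12+iy,\Pi\otimes\chi)\ll(c(1+|y|))^{103/128+\eps}.\]
By the Phragm\'en--Lindel\"of principle and the functional equation, the $L$-function is $O(c^{103/128+\eps})$ on the disc $|s-1/2|\le1/\log c$. By Cauchy's formula the same bound holds for $L^{(\nu)}(1/2,\Pi\otimes\chi)$. On the other hand, Theorem~\ref{moment} and Lemmas~\ref{Z} and \ref{orth} show that these numbers add up to $\gg c^{1-\eps}$. This gives the required number of nonzero terms. When $\nu=1$, the central value itself vanishes by Lemma~\ref{afe}.
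\end{proof}

\begin{corollary}\label{curves}
Let $\mathbf A$ be an elliptic curve over $\Q$ whose conductor $N_{\mathbf A}$ is prime to $D$, and write $\chi_E(N_{\mathbf A})=(-1)^\nu$. For large $n$, let $c$ be the part prime to $2DN_{\mathbf A}$ of the conductor of $\Z[\epsilon^n]$. Then $L(\mathbf A/E,\chi,s)$ has order exactly $\nu$ at $s=1$ for at least $c^{25/128-\eps}$ ring class characters $\chi$ of conductor $c$.
\end{corollary}

\begin{proof}
The curve is modular, and its root number over $E$ is $\chi_E(N_{\mathbf A})$. Apply Lemma~\ref{exist} and Theorem~\ref{nonvan} with $\chi_0=1$ and $\fr=\OO$.
\end{proof}

\begin{remark}
The group $\Pic\OO_c$ has $O(\omega(c))$ generators, so it has only $O_r(c^\eps)$ characters of order at most $r$. Theorem~\ref{nonvan} therefore produces characters of arbitrarily large order. For $\nu=0$, the nonvanishing in Corollary~\ref{curves} is the kind of analytic input needed in the work of Darmon and Rotger \cite{DR} on Mordell--Weil groups over ring class fields of $E$.
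\end{remark}

\section{Toral cycles on Shimura curves}\label{shimura}

Let $\mathbf B$ be an indefinite quaternion algebra over $\Q$, possibly split, that contains $E$. Let $\Gamma$ be a congruence subgroup of its group of elements of norm one. Write $X(\Gamma)$ for the quotient of the upper half plane by $\Gamma$, with its cusps added if there are any.

\begin{definition}
Let $\gamma\in\Gamma$ be such that $\Q[\gamma]\cong E$. The class in $H_1(X(\Gamma),\Z)$ of a path from a point $z$ to $\gamma z$ is called an \emph{$E$-toral cycle}.
\end{definition}

We recall the theorems of Waldspurger, Tunnell and Saito; see \cite{Wa} and \cite[Chapter~1]{YZZ}. Let $\sigma$ be an infinite-dimensional cuspidal representation of $\mathbf B^\times(\A_\Q)$, with Jacquet--Langlands transfer $\pi$. Let $\xi$ be a unitary Hecke character of $E$ whose restriction to $\A_\Q^\times$ is $\omega_\pi^{-1}$. Put
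\[\mathcal P_\xi(\phi)=\int_{E^\times\A_\Q^\times\backslash\A_E^\times}\phi(x)\xi(x)\,dx,\qquad\phi\in\sigma.\]

\begin{theorem}\label{wald}
Each space $\Hom_{E_v^\times}(\sigma_v\otimes\xi_v,\C)$ has dimension at most one. It is nonzero if $v$ splits in $E$, or if $\pi_v$ is a principal series. Suppose that all these spaces are nonzero. Then $\pi_E\otimes\xi$ has root number $+1$, and $\mathcal P_\xi\ne0$ if and only if $L(1/2,\pi_E\otimes\xi)\ne0$.
\end{theorem}

The next lemma lets us meet the local conditions.

\begin{lemma}\label{GW}
Let $\omega_\pi$ be of finite order and trivial at infinity, and let $b\in\{0,1\}$. Let $S$ be a finite set of primes that do not split in $E$. For $p\in S$, let $\xi_p$ be a character of $E_p^\times$ extending $\omega_{\pi,p}^{-1}$. Then $\omega_\pi^{-1}$ extends to a Hecke character $\chi_0$ of $E$ of finite order, with $\chi_{0,p}=\xi_p$ for $p\in S$ and $\chi_{0,\infty}=(\sgn^b,\sgn^b)$.
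\end{lemma}

\begin{proof}
The map from $\A_\Q^\times/\Q^\times\R_{>0}=\widehat\Z^\times$ to the profinite group of components of $\A_E^\times/E^\times$ is injective. Indeed, let $\epsilon_+$ generate the totally positive units. An element $x$ of the kernel is a limit of powers $\epsilon_+^{n_i}$ in $\widehat\OO^\times$. Since $x=x'$, we have $\epsilon_+^{2n_i}\to1$. By Chevalley's theorem \cite{Ch}, $2n_i\to0$ in $\widehat\Z$, so $n_i\to0$ and $x=1$. Hence $\omega_\pi^{-1}$ extends to some Hecke character $\chi_1$ of finite order.

At each $v\in S\cup\{\infty\}$, the desired character differs from $\chi_{1,v}$ by a character of $E_v^\times/\Q_v^\times$ of finite order. By Hilbert's Theorem 90, the latter has the form $z\mapsto\zeta_v(z/z')$, with $\zeta_v$ a character of $E_v^\times$ of finite order. The Grunwald--Wang theorem gives a Hecke character $\zeta$ of finite order with these components. Take $\chi_0=\chi_1\zeta/\zeta'$.
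\end{proof}

\begin{theorem}\label{toral}
The $E$-toral cycles span $H_1(X(\Gamma),\Q)$.
\end{theorem}

\begin{proof}
For a compact open subgroup $K$ of the finite adelic points $\mathbf B_f^\times$, let $X_K$ be the compactified Shimura curve of level $K$. Some component of some $X_K$ covers $X(\Gamma)$. The covering is onto in rational homology and takes toral cycles to toral cycles. So it suffices to treat the curves $X_K$.

Let $\mathcal H=\varinjlim H^1(X_K,\C)$, and let $\mathcal H_0$ consist of the classes that vanish on all the $E$-toral cycles of all the components. This condition does not depend on the level, because every toral cycle has a multiple that lifts to any given finite cover. The subspace $\mathcal H_0$ is stable under $\mathbf B_f^\times$ and under complex conjugation on the curves. We must show that it is zero.

Identify $\mathbf B\otimes\R$ with $M_2(\R)$ so that $E\otimes\R$ is diagonal. Complex conjugation is then right translation by $\iota=\diag(-1,1)$. By the Eichler--Shimura isomorphism and multiplicity one, $\mathcal H$ is a direct sum of pairwise nonisomorphic irreducible modules $\mathcal H(\sigma,b)$. Here $\sigma$ runs over the cuspidal representations whose archimedean component is the discrete series of weight $2$, and $b\in\{0,1\}$. The module $\mathcal H(\sigma,b)$ is a copy of $\sigma_f$ on which $\iota$ acts by $(-1)^b$. Its classes come from the automorphic forms $\phi=v_b\otimes\phi_f$, where $v_b=v+(-1)^b\sigma_\infty(\iota)v$ and $v$ is the holomorphic vector. Up to a constant, the class of $\phi$ restricts to $\phi(\diag(y,1)g_f)\,dy/y$ on the geodesic $y\mapsto(iy,g_f)$.

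Suppose that $\mathcal H_0\ne0$. Then it contains some $\mathcal H(\sigma,b)$. For $x\in\A_E^\times$, the orbit $y\mapsto x\diag(y,1)$, $y>0$, closes up on $X_K$ by Dirichlet's unit theorem, and represents an $E$-toral cycle. A character $\xi$ of finite order is constant on each of these orbits. Therefore
\begin{equation}\label{vanish}
\mathcal P_\xi(v_b\otimes\phi_f)=0\quad\text{for all $\phi_f$ and all $\xi$ of finite order extending $\omega_\pi^{-1}$.}
\end{equation}

The transfer $\pi$ of $\sigma$ comes from a newform of weight $2$. Let $S$ be the set of nonsplit primes that divide $D$ or the level of $\pi$. For $p\in S$, the group $E_p^\times/\Q_p^\times$ is compact, so we can choose $\xi_p$ with $\Hom_{E_p^\times}(\sigma_p\otimes\xi_p,\C)\ne0$. Take $\chi_0$ from Lemma~\ref{GW}, and let $\fr$ be the product of all the ramified primes of $E$.

Every $\chi\in\cX(c)$ is trivial on $E_v^\times$ for $v\in S\cup\{\infty\}$. So all the local spaces in Theorem~\ref{wald} are nonzero for $\xi=\chi_0\chi$, and also for $\xi=\chi_0$. In particular $\nu=0$. By Lemma~\ref{exist} and Theorem~\ref{nonvan}, we can choose $\chi$ with $L(1/2,\pi_E\otimes\chi_0\chi)\ne0$. Then $\mathcal P_{\chi_0\chi}\ne0$.

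By local uniqueness, $\mathcal P_{\chi_0\chi}$ is the product of a nonzero functional on $\sigma_f$ and the functional $W\mapsto\int_{\R^\times}W(y)\sgn(y)^b\,d^\times y$ on the Kirillov model of $\sigma_\infty$. In that model $v$ is $y\exp(-2\pi y)$ for $y>0$, and $0$ for $y<0$. So the archimedean functional takes the value $2\int_0^\infty\exp(-2\pi y)\,dy\ne0$ on $v_b$. This contradicts \eqref{vanish}.
\end{proof}

\begin{remark}
For $\mathbf B=M_2(\Q)$, this is the statement proved under GRH in \cite[\S12]{AY}. The argument there relies on unipotent elements of $\Gamma$, and there are none when $\mathbf B$ is a division algebra.
\end{remark}

\section{Remarks on the hypotheses}\label{limits}

The sieve in Section~\ref{sieve} uses Deligne's bound, so we obtain no unconditional result for Maass forms. The field $E$ is fixed because Section~\ref{hilbert} works with a fixed Hilbert modular representation. The bound on $\eta_c$ keeps the number of critical boxes small. Michel's question in its original form \cite[Question~1.1]{CN} concerns Maass forms and varying fields whose class number is at least a small power of the discriminant. Our results do not settle that form of it.

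\end{document}
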